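\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\A{{\mathcal{A}}}
\def\B{{\mathcal{B}}}
\def\F{{\mathcal{F}}}
\def\K{{\mathbb{K}}}
\def\E{{\mathbb{E}}}
\def\CC{{\mathbb{C}}}
\def\p{{\mathfrak{p}}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{define}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newenvironment{pf}[1][Proof]{\par\noindent\textbf{#1}. }{\hfill$\square$\par\medskip}

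\title{Gap theorems for the exponents of hyperplane arrangements and Terao's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in characteristic zero, every gap $d_{k+1}\ge 2d_k$ in the exponents of a free arrangement comes from modular flats. It follows that Terao's conjecture holds in every rank for lacunary exponents, with an explicit combinatorial criterion for freeness, and that the exponents of a minimal counterexample have at most Fibonacci growth. We also prove an addition theorem along modular flats, which settles a conjecture of Falk and Proudfoot and factors the Solomon-Terao polynomial. For arbitrary arrangements in characteristic zero, we show that the intersection lattice determines the Harder-Narasimhan slopes of the logarithmic derivation module up to a factor depending only on the rank.
\end{abstract}

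\section{Introduction}

Let $V$ be a vector space of dimension $\ell\ge 2$ over an infinite field $\K$, with coordinate ring $S=\K[x_1,\ldots,x_\ell]$. Let $\A$ be an essential \textbf{arrangement} in $V$, that is, a finite set of linear hyperplanes $H=\ker\alpha_H$ whose intersection is $0$. We write $L(\A)$ for its lattice of flats and $\chi(\A;t)$ for its characteristic polynomial. The \textbf{logarithmic derivation module} is
$$
D(\A):=\{\theta\in\Der S\mid \theta(\alpha_H)\in S\alpha_H\ (\forall H\in\A)\}.
$$
If $D(\A)\simeq\oplus_{i=1}^\ell S[-d_i]$, then $\A$ is called \textbf{free} with $\exp(\A)=(d_1,\ldots,d_\ell)$. We always order the exponents so that $1=d_1\le\cdots\le d_\ell$. Terao \cite{T} proved that in this case $\chi(\A;t)=\prod_i(t-d_i)$, so the exponents are combinatorial. The main problem of the subject is whether freeness is combinatorial too.

\begin{conj}[Terao, Conjecture 4.138, \cite{OT}]
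Let $\A$ and $\B$ be arrangements over $\K$ with $L(\A)\simeq L(\B)$. If $\A$ is free, then so is $\B$.
\label{Terao}
\end{conj}

Tsujie \cite{Ts} recently found a counterexample over $\mathbb{F}_{121}$. In characteristic zero the conjecture is open. It is known for at most $17$ complex lines \cite{MSS}, for special lattices such as the divisionally free ones \cite{A1}, and when all exponents are $1$ or $2$ \cite{To}. In this article we show that, in characteristic zero, the exponents alone can force enough structure on $L(\A)$ to decide freeness, with no bound on the rank or on the exponents.

For $X\in L(\A)$ let $\A_X:=\{H\in\A\mid X\subset H\}$, which we regard as an essential arrangement in $V/X$. The flat $X$ is \textbf{modular} if $X+Y\in L(\A)$ for all $Y\in L(\A)$. This depends only on the lattice. We call $X$ \textbf{proper} if $2\le\codim X\le\ell-1$. Our first result is the following.

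\begin{theorem}[Gap theorem]
Let $\operatorname{char}\K=0$, and let $\A$ be free with $\exp(\A)=(d_1,\ldots,d_\ell)$. Assume that $d_{k+1}\ge 2d_k$ for some $2\le k<\ell$. Then there are proper modular flats $X_1,\ldots,X_s$ such that $\A_{X_1},\ldots,\A_{X_s}$ are pairwise disjoint and, as multisets,
$$
\{d_{k+1},\ldots,d_\ell\}=\bigsqcup_{i=1}^s\bigl(\exp(\A_{X_i})\setminus\{1\}\bigr).
$$
\label{gap}
\end{theorem}

Here and below, $\setminus\{1\}$ removes one copy of $1$. A smaller gap already produces a modular flat.

\begin{theorem}
Let $\operatorname{char}\K=0$ and $\ell\ge3$. If $\A$ is free and has no proper modular flat, then
\begin{equation}
d_3\le 2d_2-1,\qquad d_{k+1}\le d_k+d_{k-1}-1\quad(3\le k<\ell).
\label{fib}
\end{equation}
In particular $d_k-1\le f_k(d_2-1)$ for $k\ge2$, where $f_2,f_3,f_4,\ldots=1,2,3,5,\ldots$ are the Fibonacci numbers.
\label{Fib}
\end{theorem}

The bound on $d_3$ is attained by the Coxeter arrangement of type $H_3$, and the bound on $d_4$ by those of types $F_4$ and $H_4$. Both theorems fail in positive characteristic, see \S6.

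To apply the gap theorem to Conjecture \ref{Terao}, we use an invariant of the lattice. For $B\subset\A$ put $\rk B:=\codim\cap_{H\in B}H$.

\begin{define}
For a partition $\pi$ of $\A$ into $|\pi|$ nonempty blocks, let
$$
k(\pi):=\ell-\sum_{B\in\pi}(\rk B-1).
$$
Let $c:[1,\ell]\to\mathbb{R}$ be the largest convex function such that $c(k(\pi))\le|\pi|$ whenever $k(\pi)\ge1$. The \textbf{partition exponents} of $\A$ are $\gamma_1:=1$ and $\gamma_k:=c(k)-c(k-1)$ for $2\le k\le\ell$.
\end{define}

Note that $c(1)=1$ and $c(\ell)=|\A|$. We call a sequence of integers $1=d_1\le d_2\le\cdots\le d_\ell$ \textbf{lacunary} if $d_{k+1}\ge2d_k$ for all $2\le k<\ell$.

\begin{theorem}[Terao's conjecture for lacunary exponents]
Let $\operatorname{char}\K=0$, and assume that $\chi(\A;t)=\prod_{k=1}^\ell(t-d_k)$ with $(d_1,\ldots,d_\ell)$ lacunary. Then $\A$ is free if and only if $\gamma_k=d_k$ for all $k$. In particular, Conjecture \ref{Terao} is true for all free arrangements with lacunary exponents. When $\K=\CC$, the complements of these free arrangements are $K(\pi,1)$ spaces.
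\label{lacunary}
\end{theorem}

In each rank the lacunary sequences have logarithmic density one, i.e., density one for the weight $1/(d_2\cdots d_\ell)$.

For other exponents we need to know how freeness behaves along a modular flat $X\ne 0,V$. Choose $v\in V$ outside all $H\in\A_X$, and put $L:=X+\K v$. The \textbf{fiber} of $\A$ along $X$ is the arrangement
$$
\F_X:=\{H\cap L\mid H\in\A\}
$$
in $L$. Falk and Proudfoot conjectured that $\A$ is free if $\A_X$ and $\F_X$ are free (Conjecture 3.11 in \cite{FP}; see also \S9 of \cite{LLM}). We prove a stronger statement, in which $\A_X$ need not be free. It applies also to the \textbf{Solomon-Terao polynomial} \cite{ST}
$$
\Psi(\A;x,t):=\sum_{q=0}^\ell\Hilb(D^q(\A);x)(t(x-1)-1)^q,
$$
where $D^q(\A)$ is the module of logarithmic $q$-derivations. Abe \cite{A2} proved addition-deletion theorems for $\Psi$ with respect to one hyperplane. The next theorem adds all of $\A\setminus\A_X$ at once.

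\begin{theorem}[Modular addition theorem]
Let $X\neq0,V$ be a modular flat of dimension $p$. The characteristic of $\K$ is arbitrary.

(1)\,\, If $\F_X$ is free with $\exp(\F_X)=(1,e_1,\ldots,e_p)$, then
$$
D(\A)\simeq\bigl(S\otimes_{\K[V/X]}D(\A_X)\bigr)\oplus\bigoplus_{i=1}^pS[-e_i]
$$
and
$$
\Psi(\A;x,t)=\Psi(\A_X;x,t)\prod_{i=1}^p(1+x+\cdots+x^{e_i-1}-tx^{e_i}).
$$

(2)\,\, $\A$ is free if and only if $\A_X$ and $\F_X$ are both free.
\label{modular}
\end{theorem}

\begin{cor}
Suppose that Conjecture \ref{Terao} fails for a free arrangement $\A$ in characteristic zero. Then it fails for a free arrangement $\A'$ without proper modular flats, such that $\exp(\A')$ is a subsequence of $\exp(\A)$ and satisfies (\ref{fib}).
\label{minimal}
\end{cor}

We do not settle Conjecture \ref{Terao} in characteristic zero. Corollary \ref{minimal} describes the case that remains.

Finally, the gap theorem extends to non-free arrangements. The role of the exponents is then played by the slopes
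$$
\mu(\A)=(\mu_1,\ldots,\mu_\ell),\qquad 1=\mu_1\le\cdots\le\mu_\ell,
$$
of the Harder-Narasimhan filtration of $D(\A)$, see \S2. If $\A$ is free, then $\mu(\A)=\exp(\A)$. For $\ell=3$ the slopes determine the generic splitting type. The generalized Terao conjecture asserted that this type is combinatorial, and it was disproved in \cite{AAS}. It is nevertheless true up to a bounded factor, and so is its analogue for the slopes in every rank.

\begin{theorem}
Let $\K$ be algebraically closed of characteristic zero, and let $\A$ be any essential arrangement.

(1)\,\, We have $\mu_1+\cdots+\mu_k\le\gamma_1+\cdots+\gamma_k$ for all $k$. If $\mu_{k+1}>2\mu_k-1$, then equality holds, and there are flats $X_1,\ldots,X_s$ with pairwise disjoint $\A_{X_i}$ such that
$$
\{\mu_{k+1},\ldots,\mu_\ell\}=\bigsqcup_{i=1}^s\bigl(\mu(\A_{X_i})\setminus\{1\}\bigr).
$$

(2)\,\, For all $k$,
$$
2^{2-\ell}(\gamma_k-1)\le\mu_k-1\le2^{\ell-2}(\gamma_k-1).
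$$
\label{coarse}
\end{theorem}

\begin{rem}
The closest earlier result to Theorem \ref{gap} is its case $\ell=3$. This follows from the classical fact that a plane foliation of degree $r$ with more than $3r$ invariant lines is a pencil of lines. That fact is proved with the inflection divisor \cite{Pe}, which is applied to Conjecture \ref{Terao} in \cite{MSS}. In higher rank we use instead the flat connection on $D(\A)$, a familiar tool for Coxeter arrangements (see \cite{Y}). A gap yields a foliation by linear subspaces, and the main step is to recover a partition of $\A$ from it. The function $\sum_B(\rk B-1)$ is the one in the Dilworth truncation, and Proposition \ref{key} (2) is closely related to Lov\'asz's theorem on generic hyperplane sections \cite{Lo}. The polygon $c$ records Narayanan's principal lattice of partitions \cite{N}.
\end{rem}

This article is organized as follows. Notation and basic facts on degrees and partitions are collected in \S2. In \S3 we prove Theorem \ref{modular}. The results on free arrangements in characteristic zero are proved in \S4, and Theorem \ref{coarse} in \S5. Examples and two problems are given in \S6.

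\section{Preliminaries}

All modules are finitely generated and graded, and derivations are graded by the degrees of their coefficients. Let $\theta_E=\sum_ix_i\partial_{x_i}$ be the Euler derivation. The module $D^q(\A)$ consists of the $P\in\wedge^q\Der S$ with $P(\alpha_H,g_2,\ldots,g_q)\in S\alpha_H$ for all $H\in\A$ and $g_i\in S$.

We use the following standard facts, see \cite{OT} and \cite{ST}. The module $D^q(\A)$ is reflexive. It agrees with $\wedge^qD(\A)$ in codimension one, so $D^q(\A)=(\wedge^qD(\A))^{**}$. The submodule $S\theta_E$ is a direct summand of $D(\A)$. The localization $D(\A)_\p$ depends only on the hyperplanes with $\alpha_H\in\p$. If $\A$ is free, then so is every $\A_X$.

For a torsion-free module $M$ of rank $r$, define $\deg M$ by
$$
(\wedge^rM)^{**}\simeq S[-\deg M].
$$
This is additive on short exact sequences of torsion-free modules, and $\deg D(\A)=|\A|$. A rank $r$ submodule of $S[-d]^N$ has degree at least $rd$. An injection between torsion-free modules of equal rank and degree has constant determinant. Hence it is an isomorphism in codimension one, and an isomorphism if both modules are reflexive.

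The \textbf{slope} of $M$ is $\deg M/r$, and $M$ is \textbf{semistable} if no nonzero submodule has smaller slope. (The sign is opposite to the one used for sheaves.)

\begin{theorem}[\S1.6 and Theorem 3.1.4, \cite{HL}]
Let $\K$ be algebraically closed. A torsion-free module $M$ of rank $r$ has a unique filtration by saturated submodules whose quotients are semistable with strictly increasing slopes. Let $\mu_1(M)\le\cdots\le\mu_r(M)$ be these slopes, each repeated according to the rank of the quotient. They do not change if $M$ is modified in codimension two, and the following hold.

(1)\,\, Every submodule of rank $k$ has degree at least $\mu_1(M)+\cdots+\mu_k(M)$.

(2)\,\, If $\operatorname{char}\K=0$, then every nonzero torsion-free quotient of $M\otimes M$ has slope at most $2\mu_r(M)$.
\label{HN}
\end{theorem}

Put $\mu_k:=\mu_k(D(\A))$, computed over the algebraic closure, and
$$
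h(k):=\mu_1+\cdots+\mu_k.
$$
Since $\A$ is essential, $\theta\mapsto(\theta(\alpha_H)/\alpha_H)_H$ embeds $D(\A)$ into $S[-1]^{|\A|}$. As $\deg S\theta_E=1$, we get $\mu_1=1$. So $h$ is convex and strictly increasing, with $h(1)=1$ and $h(\ell)=|\A|$.

For a partition $\pi$ of $\A$, define a saturated submodule of $D(\A)$ by
$$
F_\pi:=\{\theta\in D(\A)\mid \theta(\alpha_H)/\alpha_H\ \mbox{depends only on the block containing}\ H\}.
$$

\begin{lemma}
We have $\rk F_\pi\ge k(\pi)$ and $\deg F_\pi\le|\pi|$. Consequently $h(k)\le c(k)$ for all $k$, and $1\le\gamma_2\le\cdots\le\gamma_\ell$.
\label{Fpi}
\end{lemma}

\begin{pf}
For $B\in\pi$ let $W_B\subset V^*$ be the span of the $\alpha_H$ with $H\in B$. Then $F_\pi$ is isomorphic to the kernel of
$$
\Der S\oplus\bigoplus_{B\in\pi}S[-1]\to\bigoplus_{B\in\pi}\mathrm{Hom}_\K(W_B,S),\qquad
(\theta,(g_B))\mapsto\bigl((\theta-g_B\theta_E)|_{W_B}\bigr)_B.
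$$
The source has rank $\ell+|\pi|$ and degree $|\pi|$. The image has rank at most $\sum_B\rk B$ and nonnegative degree. This gives the first assertion.

If $k(\pi)\ge1$, then $h(k(\pi))\le h(\rk F_\pi)\le|\pi|$. Since $h$ is convex, $h\le c$. Finally $\gamma_2\ge\mu_2\ge1$, because $h(1)=c(1)$.
\end{pf}

The next lemma is due to Narayanan \cite{N}. We include its short proof.

\begin{lemma}
Put $w_\lambda(\pi):=\sum_{B\in\pi}(\rk B-\lambda)$. If $\lambda>\lambda'$, $\pi$ minimizes $w_\lambda$ and $\pi'$ minimizes $w_{\lambda'}$, then $\pi$ refines $\pi'$.
\label{refine}
\end{lemma}

\begin{pf}
Suppose that $B\in\pi$ meets exactly the blocks $B_1',\ldots,B_m'$ of $\pi'$, with $m\ge2$. Splitting $B$ does not decrease $w_\lambda$, so $\sum_i\rk(B\cap B_i')-\rk B\ge(m-1)\lambda$. By submodularity,
$$
\rk\bigcup_iB_i'\le\rk B+\sum_i\bigl(\rk B_i'-\rk(B\cap B_i')\bigr)\le\sum_i\rk B_i'-(m-1)\lambda.
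$$
So merging the $B_i'$ decreases $w_{\lambda'}$ by at least $(m-1)(\lambda-\lambda')>0$, a contradiction.
\end{pf}

\section{Modular flats and surjectivity}

For a flat $X$, let $T_X:=S\otimes_{\K[V/X]}D(\A_X)$. It consists of the $\psi\in S\otimes(V/X)$ with $\psi(\alpha_H)\in S\alpha_H$ for all $H\in\A_X$. The projection $V\to V/X$ gives an exact sequence
\begin{equation}
0\rightarrow N_X\rightarrow D(\A)\stackrel{\rho_X}{\rightarrow}T_X,
\qquad N_X:=D(\A)\cap(S\otimes X).
\label{seq}
\end{equation}
Modularity of $X$ is closely tied to the right exactness of (\ref{seq}).

\begin{lemma}
(1)\,\, If $\rho_X$ is surjective, then $X$ is modular.

(2)\,\, If $X$ is modular, then $\rho_X$ is surjective at every prime $\p$ at which $D(\A)_\p$ is free.
\label{surj}
\end{lemma}

\begin{pf}
(1)\,\, Let $Y\in L(\A)$, let $\overline{Y}:=(X+Y)/X$, and let $\overline{Z}\subset V/X$ be the smallest flat of $\A_X$ containing $\overline{Y}$. Every element of $D(\A)$ is tangent to $Y$. By surjectivity, every element of $D(\A_X)$ is tangent to $\overline{Y}$. Let $g$ be the product of the $\alpha_H$ with $H\in\A_X$ and $H\not\supset Y$. For $u\in\overline{Z}$ we have $g\partial_u\in D(\A_X)$, and $g$ does not vanish identically on $\overline{Y}$. Hence $u\in\overline{Y}$. Thus $\overline{Y}=\overline{Z}$, and $X+Y\in L(\A)$.

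(2)\,\, The free locus of $D(\A)$ is open. So it is enough to show that it contains no minimal prime $\p$ of $\coker\rho_X$. Suppose that it does, and let $Y$ be the intersection of the $H$ with $\alpha_H\in\p$. Then $\A_Y$ is free. By modularity $X+Y$ is a flat containing $Y$, so $\A_{X+Y}=\A_X\cap\A_Y$ is free too.

The constant derivations along $Y$ map onto those along $(X+Y)/X$. Hence $\coker\rho_X$ agrees at $\p$ with the cokernel of $T_Y\to T_{X+Y}$. This is a map between free modules of ranks $r:=\codim Y$ and $r':=\codim(X+Y)$. If $r'\le1$, then it is surjective, since $T_{X+Y}$ is generated by the Euler derivation. If $r'\ge2$, then the minimal primes of its ideal of maximal minors have height at most $r-r'+1<r$ (Theorem 13.10 in \cite{M}). But $\p$ contains the ideal of $Y$, so its height is at least $r$. This is a contradiction.
\end{pf}

The following depth count is the principle behind Abe's free surjection theorem (\S3 of \cite{A2}).

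\begin{lemma}
Let $0\to N\to M\to T$ be exact, with $N$ free and $M,T$ reflexive. If $M\to T$ is surjective at all primes of height at most two, then it is surjective.
\label{FST}
\end{lemma}

\begin{pf}
Otherwise localize at a minimal prime of the cokernel. Its height is at least three. The cokernel is nonzero of finite length and $\operatorname{depth}T\ge2$, so $M/N$ has depth one. On the other hand, $\operatorname{depth}M/N\ge\min\{\operatorname{depth}M,\operatorname{depth}N-1\}\ge2$.
\end{pf}

We also need a variant of the splitting criterion of Horrocks and Abe-Yoshinaga \cite{AY}. Its proof follows an argument of Koll\'ar \cite{K}.

\begin{lemma}
Let $M$ be a reflexive $S$-module, and let $L\subset V$ be a linear subspace with coordinate ring $S_L$. Assume that $M$ is free at every point of $\operatorname{Spec}S_L$ of codimension at most two in $L$, and that $(M\otimes S_L)^{**}$ is a free $S_L$-module. Then $M$ is free.
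\label{lift}
\end{lemma}

\begin{pf}
The non-free locus $\Sigma$ of $M$ is a cone. If $\dim L\le2$, then $0\notin\Sigma$ and $M$ is free. Otherwise $\Sigma\cap L'$ has codimension at least three in $L'$ for every linear subspace $L'\supset L$. Consider the modules $(M\otimes S_{L'})^{**}$ along a flag from $L$ to $V$. They agree with $M\otimes S_{L'}$ outside $\Sigma$. So by induction we may assume that $L=\ker z$ is a hyperplane.

The module $\overline{M}:=M/zM$ is torsion-free over $S_L$. Let $C:=\overline{M}^{**}/\overline{M}$. Suppose that $C\ne0$, and localize at a minimal prime $\p\subset S$ of $C$. Its height $m$ is at least four. Since $\overline{M}^{**}$ is free, we have $H^1_\p(\overline{M})=C_\p$ and $H^2_\p(\overline{M})=0$. Hence $z$ acts surjectively on $H^2_\p(M)$.

Since $M$ is reflexive, its projective dimension is at most $m-3$ at each prime strictly contained in $\p$. So $\Ext^{m-2}(M,S)_\p$ has finite length, and by local duality so does $H^2_\p(M)$. Therefore $H^2_\p(M)=0$. As $H^1_\p(M)=0$, we obtain $H^1_\p(\overline{M})=0$, a contradiction. Thus $\overline{M}$ is free, and so is $M$.
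\end{pf}

Now let $X$ be modular and $L=X+\K v$ as in \S1. If $Y\in L(\A)$ and $X+Y\ne V$, then the flat $X+Y$ lies in a hyperplane of $\A_X$, so $v\notin X+Y$. Hence
\begin{equation}
\dim(Y\cap L)=
\begin{cases}
\dim(X\cap Y)+1&\mbox{if }X+Y=V,\\
\dim(X\cap Y)&\mbox{otherwise.}
\end{cases}
\label{fiber}
\end{equation}
In particular, $L(\F_X)$ depends only on $L(\A)$ and its element $X$. Applying (\ref{fiber}) to intersections of two hyperplanes, we see that the $H\cap L$ with $H\in\A\setminus\A_X$ are pairwise distinct. The only other member of $\F_X$ is $X$.
\medskip

\begin{pf}[Proof of Theorem \ref{modular}]
Put $\A^\circ:=\A\setminus\A_X$ and $N:=N_X$. Then $N$ consists of the $\theta\in S\otimes X$ that are tangent to all $H\in\A^\circ$. Similarly, $D(\F_X)=S_L\theta_E\oplus N'$, where $N'$ consists of the $\theta\in S_L\otimes X$ that are tangent to all $H\cap L$ with $H\in\A^\circ$.

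A point of codimension one in $L$ lies on at most one $H\in\A^\circ$, and $X\not\subset H$. So the natural map $N\otimes S_L\to N'$ is an isomorphism at such a point. Hence
\begin{equation}
(N\otimes S_L)^{**}\simeq N'.
\label{restr}
\end{equation}

Next let $\p$ be a point of codimension at most two in $L$. We claim that $N_\p$ is free. Let $Y$ be the intersection of the $H\in\A^\circ$ with $\alpha_H\in\p$, so that $Y\cap L$ has codimension at most two in $L$. If $X+Y=V$, then $\codim Y\le2$ by (\ref{fiber}). Choosing a complement of $X$ inside $Y$, we see that $N_\p$ is extended from the derivation module of an arrangement of rank at most two in $X$, which is free. If $X+Y\ne V$, then $X\cap Y$ is a hyperplane of $X$ by (\ref{fiber}). Then $N_\p$ is the direct sum of $S_\p\otimes(X\cap Y)$ and a principal ideal. This proves the claim.

(1)\,\, By the claim, (\ref{restr}) and Lemma \ref{lift}, we have $N\simeq\oplus_iS[-e_i]$. The reflexive module $D(\A)$ is free at all primes of height at most two. So $\rho_X$ is surjective by Lemmas \ref{surj} (2) and \ref{FST}.

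We show that (\ref{seq}) splits. Put $S_0:=\K[V/X]$ and $Q:=\prod_{H\in\A^\circ}\alpha_H$. Since $\K$ is infinite, we can write $S=S_0[y_1,\ldots,y_p]$ so that $Q$ is monic in $y_1$ up to a scalar. Division with remainder in $y_1$ gives a graded $S_0$-linear map $S[1/Q]\to S$, $f\mapsto[f]$, which is the identity on $S$.

Let $\varphi_1,\ldots,\varphi_p$ be a homogeneous basis for $N$. It is also a basis for $S[1/Q]\otimes X$. For $\theta\in D(\A)$, write $\sum_j\theta(y_j)\partial_{y_j}=\sum_if_i\varphi_i$ with $f_i\in S[1/Q]$. Then $\theta\mapsto\sum_i[f_i]\varphi_i$ is an $S_0$-linear retraction onto $N$. Hence $\rho_X$ has a graded $S_0$-linear section. Restricting it to $D(\A_X)$ and extending it $S$-linearly, we obtain $D(\A)\simeq T_X\oplus N$.

Taking reflexive exterior powers gives
$$
D^q(\A)\simeq\bigoplus_j(\wedge^jN)\otimes_{S_0}D^{q-j}(\A_X).
$$
Therefore
$$
\Psi(\A;x,t)=\Psi(\A_X;x,t)\prod_{i=1}^p\frac{1+x^{e_i}(t(x-1)-1)}{1-x},
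$$
which is the stated formula.

(2)\,\, The ``if'' part follows from (1). Conversely, let $\A$ be free. Then $\A_X$ is free, and $\rho_X$ is surjective by Lemma \ref{surj} (2). So $N$ is free, and $\F_X$ is free by (\ref{restr}).
\end{pf}

\section{Proof of main results}

From now on $\operatorname{char}\K=0$. For $\theta,\varphi\in\Der S$, put
$$
\nabla_\theta\varphi:=\sum_{i=1}^\ell\theta(\varphi(x_i))\partial_{x_i}.
$$
This connection is flat and torsion-free:
\begin{equation}
\nabla_\theta\nabla_\varphi-\nabla_\varphi\nabla_\theta=\nabla_{[\theta,\varphi]},\qquad
[\theta,\varphi]=\nabla_\theta\varphi-\nabla_\varphi\theta.
\label{flat}
\end{equation}
For a linear form $\alpha$ we have $(\nabla_\theta\varphi)(\alpha)=\theta(\varphi(\alpha))$. Hence, if $\theta,\varphi\in D(\A)$ have degrees $d$ and $e$, then $\nabla_\theta\varphi\in D(\A)_{d+e-1}$.

\begin{define}
A saturated graded submodule $F\subset D(\A)$ is \textbf{closed} if $\theta_E\in F$ and $\nabla_\theta\varphi\in F$ for all $\theta,\varphi\in F$. Its \textbf{associated partition} of $\A$ puts $H$ and $H'$ in the same block when $\theta(\alpha_H/\alpha_{H'})=0$ for all $\theta\in F$.
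\end{define}

For example, every $F_\pi$ is closed. Indeed, if $\theta(\alpha)=f\alpha$ and $\varphi(\alpha)=g\alpha$, then $(\nabla_\theta\varphi)(\alpha)=(\theta(g)+fg)\alpha$. The following converse to Lemma \ref{Fpi} is the key to our results.

\begin{prop}
Let $F$ be a closed submodule of rank $k$, with associated partition $\pi$. Then

(1)\,\, $|\pi|\le\deg F$, and

(2)\,\, $k(\pi)\ge k$.

\noindent
In particular, $\deg F\ge c(k)$.
\label{key}
\end{prop}

\begin{pf}
Let $\widetilde{F}$ be the span of $F$ over the fraction field $\K(V)$ of $S$. It is closed under $\nabla$ by the Leibniz rule. After renumbering the coordinates, it has a basis
$$
\delta_i=\partial_{x_i}+\sum_{j>k}a_{ij}\partial_{x_j}\qquad(1\le i\le k).
$$
Let $\E\subset\K(V)$ be the field of functions killed by all $\delta_i$. The first $k$ coefficients of $\nabla_{\delta_{i'}}\delta_i\in\widetilde{F}$ vanish, so this derivation is zero. Hence $a_{ij}\in\E$.

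Since $\theta_E\in\widetilde{F}$, we have $\theta_E=\sum_{i\le k}x_i\delta_i$. That is, $x_j=\sum_{i\le k}a_{ij}x_i$ for $j>k$. The $\delta_i$ are $\E$-derivations dual to $x_1,\ldots,x_k$, and the characteristic is zero. So $x_1,\ldots,x_k$ are algebraically independent over $\E$. We obtain a degree-preserving inclusion
$$
S\subset R:=\E[x_1,\ldots,x_k]
$$
into a polynomial ring. Two hyperplanes are in the same block exactly when their forms are proportional in $R$. Choose one form $\alpha_B$ from each block $B$. Then the $\alpha_B$ are pairwise non-proportional linear forms in $R$.

(1)\,\, Let $P\in D^k(\A)$ be a homogeneous generator of $(\wedge^kF)^{**}$. Then $P=f\,\delta_1\wedge\cdots\wedge\delta_k$, where $f=P(x_1,\ldots,x_k)$ is a nonzero polynomial of degree $\deg F$. Write $\alpha_B=\sum_{i\le k}b_ix_i$ in $R$, say with $b_1\ne0$. Then
$$
b_1f=P(\alpha_B,x_2,\ldots,x_k)\in S\alpha_B.
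$$
So every $\alpha_B$ divides $f$ in $R$. Hence $|\pi|\le\deg f=\deg F$.

(2)\,\, For each block $B$, extend $\alpha_B$ to a basis $\alpha_B,\beta_{B,1},\ldots,\beta_{B,\rk B-1}$ of $W_B$ consisting of defining forms of members of $B$. Put $u_{B,j}:=\beta_{B,j}/\alpha_B\in\E$. The forms $du_{B,j}$ annihilate $\widetilde{F}$, so they lie in a $\K(V)$-space of dimension $\ell-k$. It is therefore enough to show that they are linearly independent.

Suppose not. By the Jacobian criterion, the $u_{B,j}$ are algebraically dependent over $\K$. Differentiating a relation of least degree gives $\sum b_{B,j}\,du_{B,j}=0$, with $b_{B,j}\in\E$ not all zero. This reads
$$
\sum_{B\in\pi}\frac{\omega_B}{\alpha_B}=0,\qquad
\omega_B:=\sum_jb_{B,j}(d\beta_{B,j}-u_{B,j}\,d\alpha_B)\in\bigoplus_{i=1}^\ell\E\,dx_i.
$$
The $\alpha_B$ are pairwise non-associate primes of $R$, so the $1/\alpha_B$ are linearly independent over $\E$. Hence every $\omega_B$ is zero. For fixed $B$, the constant forms $d\alpha_B,d\beta_{B,1},d\beta_{B,2},\ldots$ are independent. So all $b_{B,j}$ vanish, a contradiction.

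Finally, $c$ is increasing by Lemma \ref{Fpi}, so $c(k)\le c(k(\pi))\le|\pi|\le\deg F$.
\end{pf}

When a closed submodule has the least possible degree, we can identify the quotient.

\begin{prop}
Let $F$ be a closed submodule of rank $k$ and degree $h(k)$. Then $c(k)=h(k)$. Moreover, there are flats $X_1,\ldots,X_s$ of codimension at least two, with pairwise disjoint $\A_{X_i}$ and $\sum_i(\codim X_i-1)=\ell-k$, such that the $\rho_{X_i}$ induce an injection
\begin{equation}
D(\A)/F\longrightarrow\bigoplus_{i=1}^sT_{X_i}/S\theta_E
\label{quot}
\end{equation}
which is an isomorphism in codimension one.
\label{structure}
\end{prop}

\begin{pf}
Let $\pi$ be the associated partition, so that $F\subset F_\pi$. Proposition \ref{key} and Lemma \ref{Fpi} give $c(k)=h(k)$ and
$$
h(k)\le h(k(\pi))\le h(\rk F_\pi)\le\deg F_\pi\le|\pi|\le\deg F=h(k).
$$
As $h$ is strictly increasing, $k(\pi)=\rk F_\pi=k$ and $|\pi|=\deg F$. Since $F$ is saturated, $F=F_\pi$.

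Let $B_1,\ldots,B_s$ be the blocks with more than one element, and put $X_i:=\cap_{H\in B_i}H$. If $\alpha_H\in W_{B_i}$, then $\alpha_H/\alpha_{B_i}$ is killed by $F$. Hence $B_i=\A_{X_i}$. The kernel of $D(\A)\to\oplus_iT_{X_i}/S\theta_E$ is $F_\pi$, so (\ref{quot}) is well defined and injective. Its target is reflexive, of rank $\ell-k(\pi)=\ell-k$ and of degree
$$
\sum_i(|B_i|-1)=|\A|-|\pi|=\deg(D(\A)/F).
$$
Thus (\ref{quot}) is an isomorphism in codimension one.
\end{pf}

For the next two proofs, let $\theta_1=\theta_E,\theta_2,\ldots,\theta_\ell$ be a basis for $D(\A)$ with $\deg\theta_i=d_i$. Put $F_k:=\oplus_{i\le k}S\theta_i$, so that $\deg F_k=h(k)$.
\medskip

\begin{pf}[Proof of Theorem \ref{gap}]
For $a,b\le k$, the derivation $\nabla_{\theta_a}\theta_b$ has degree at most $2d_k-1<d_{k+1}$, so it lies in $F_k$. Hence $F_k$ is closed. The rest of the proof uses only this fact and $2\le k<\ell$.

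Apply Proposition \ref{structure}. Since $D(\A)/F_k$ is free, (\ref{quot}) is an isomorphism. This gives the equality of exponents. It also shows that each $\rho_{X_i}$ is surjective, because $\theta_E$ lies in its image. So $X_i$ is modular by Lemma \ref{surj} (1). Finally $s\ge1$ and $2\le\codim X_i\le\ell-k+1\le\ell-1$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{Fib}]
By the preceding proof, no $F_k$ with $2\le k<\ell$ is closed. In particular $d_3\le2d_2-1$.

Suppose that $d_{k+1}\ge d_k+d_{k-1}$ for some $3\le k<\ell$. Comparing degrees, we get
\begin{equation}
\nabla_{\theta_a}F_k\subset F_k,\qquad\nabla_{F_k}\theta_a\subset F_k\qquad(a<k).
\label{null}
\end{equation}
Since $F_k$ is not closed, $\nabla_{\theta_k}\theta_k\notin F_k$. Let $a,b<k$, and write $\nabla_{\theta_a}\theta_b=f\theta_k+\varphi$ with $\varphi\in F_{k-1}$. By (\ref{flat}) and (\ref{null}), modulo $F_k$ we have
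$$
f\,\nabla_{\theta_k}\theta_k\equiv\nabla_{\theta_k}\nabla_{\theta_a}\theta_b
=\nabla_{\theta_a}\nabla_{\theta_k}\theta_b+\nabla_{[\theta_k,\theta_a]}\theta_b\equiv0.
$$
Hence $f=0$. So $F_{k-1}$ is closed, a contradiction. This proves (\ref{fib}), and the last assertion follows by induction on $k$.
\end{pf}

\begin{pf}[Proof of Corollary \ref{minimal}]
Let $\B$ be non-free with $L(\B)\simeq L(\A)$. Suppose that $\A$ has a proper modular flat $X$. The corresponding flat of $\B$ is modular. The two localizations have isomorphic lattices, and by (\ref{fiber}) so do the two fibers. By Theorem \ref{modular}, $\A_X$ and $\F_X$ are free, and their exponents are subsequences of $\exp(\A)$. By the same theorem, the localization or the fiber of $\B$ is not free. This gives a counterexample of smaller rank. Repeat until no proper modular flat is left, and apply Theorem \ref{Fib}.
\end{pf}

\begin{pf}[Proof of Theorem \ref{lacunary}]
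If $\A$ is free, then $\exp(\A)=(d_1,\ldots,d_\ell)$, and $F_k$ is closed for $2\le k<\ell$. So $c(k)=h(k)$ for all $k$ by Proposition \ref{structure}, and $\gamma_k=d_k$.

Conversely, assume that $\gamma_k=d_k$ for all $k$. We first construct a filtration of $D(\A)$. For $2\le k<\ell$ we have $\gamma_k<\gamma_{k+1}$, so $(k,c(k))$ is a vertex of the graph of $c$. Hence there is a partition $\pi_k$ with $k(\pi_k)=k$ and $|\pi_k|=c(k)$.

Choose $\tau_k$ with $\gamma_k<\tau_k<\gamma_{k+1}$. Then $\pi_k$ minimizes
$$
|\pi|-\tau_kk(\pi)=\tau_k\bigl(w_{1-1/\tau_k}(\pi)-\ell\bigr)
$$
among all partitions. (Those with $k(\pi)\le0$ give a larger value than the partition with one block.) So $\pi_{k+1}$ refines $\pi_k$ by Lemma \ref{refine}. Let $\pi_1$ be the partition with one block and $\pi_\ell$ the partition into singletons. Putting $G_k:=F_{\pi_k}$, we get
$$
S\theta_E=G_1\subset G_2\subset\cdots\subset G_\ell=D(\A).
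$$

By Lemma \ref{Fpi}, $\rk G_k\ge k$ and $\deg G_k\le c(k)$. By Proposition \ref{key}, $\deg G_k\ge c(\rk G_k)$. Since $c$ is strictly increasing, $\rk G_k=k$ and $\deg G_k=c(k)$. Therefore
$$
G_k/G_{k-1}\simeq I_k[-d_k],
$$
where $I_k$ is $S$ or an ideal of height at least two.

Next we show that no $I_k$ has height two. For a module $M$, put
$$
\sigma(M):=\Bigl(x\frac{d}{dx}\Bigr)^2\bigl((1-x)^\ell\Hilb(M;x)\bigr)\Big|_{x=1}.
$$
This is additive, with $\sigma(S[-d])=d^2$ and $\sigma(S/S\alpha_H)=-1$. If $\dim M\le\ell-2$, then $\sigma(M)$ is twice the multiplicity of $M$ in dimension $\ell-2$. Consider the exact sequence
$$
0\rightarrow D(\A)\rightarrow\Der S\rightarrow\bigoplus_{H\in\A}S/S\alpha_H\rightarrow C\rightarrow0.
$$
It gives $\sigma(D(\A))=n+\sigma(C)$, where $n:=|\A|$.

The module $C$ is supported on the flats $Y$ of codimension two. Put $m_Y:=|\A_Y|$, so that $\exp(\A_Y)=(1,m_Y-1)$. The same sequence for $\A_Y$ shows that $Y$ contributes $1+(m_Y-1)^2-m_Y=(m_Y-1)(m_Y-2)$ to $\sigma(C)$. Now $\sum_Ym_Y(m_Y-1)=n(n-1)$, and $\sum_Y(m_Y-1)$ is the coefficient of $t^{\ell-2}$ in $\chi(\A;t)$. Hence
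$$
\sigma(D(\A))=n^2-2\sum_{i<j}d_id_j=\sum_kd_k^2.
$$
The filtration gives $\sigma(D(\A))=\sum_kd_k^2-\sum_{k\ge2}\sigma(S/I_k)$. So each $S/I_k$ is supported in codimension at least three.

If $G_{k-1}$ is free, then Lemma \ref{FST} applies to $0\to G_{k-1}\to G_k\to S[-d_k]$, since the saturated submodule $G_k$ is reflexive. Thus $I_k=S$ and $G_k$ is free. By induction $\A$ is free. As $\chi(\A;t)$ and the $\gamma_k$ depend only on $L(\A)$, Conjecture \ref{Terao} follows for lacunary exponents.

For the last assertion we use induction on $\ell$, the case $\ell\le2$ being well known. If $\ell\ge3$, then Theorem \ref{gap} gives a proper modular flat $X$. By Theorem \ref{modular}, $\A_X$ and $\F_X$ are free with lacunary exponents, so their complements are aspherical. By the modular fibration theorem (\cite{Pa}, \cite{FP}), the complement of $\A$ is a fiber bundle over that of $\A_X$, whose fiber is the projectivized complement of $\F_X$. Hence it is aspherical.
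\end{pf}

\section{The gap theorem for non-free arrangements}

Without a basis, we replace the comparison of degrees by a comparison of slopes. This use of the second fundamental form is modelled on the proof of the Grauert-M\"ulich theorem (\S3.1 of \cite{HL}).
\medskip

\begin{pf}[Proof of Theorem \ref{coarse}]
(1)\,\, The inequality is Lemma \ref{Fpi}. Assume that $\mu_{k+1}>2\mu_k-1$. Since $\mu_k\ge1$, we have $\mu_{k+1}>\mu_k$. So the Harder-Narasimhan filtration has a term $F$ of rank $k$ and degree $h(k)$. Every nonzero submodule of $D(\A)/F$ has slope at least $\mu_{k+1}>1$. In particular $\theta_E\in F$.

By the Leibniz rule, $\theta\otimes\varphi\mapsto\nabla_\theta\varphi$ defines an $S$-linear map
$$
F\otimes F\longrightarrow D(\A)/F
$$
which lowers degrees by one. If its image were nonzero, then by Theorem \ref{HN} (2) it would have slope at most $2\mu_k-1<\mu_{k+1}$. This is impossible, so $F$ is closed. Now Proposition \ref{structure} gives $h(k)=c(k)$, and the statement on slopes follows from (\ref{quot}).

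(2)\,\, The case $k=1$ is trivial. Let $J$ consist of $1$, $\ell$ and all $j$ with $\mu_{j+1}>2\mu_j-1$. By (1), $h=c$ on $J$. Let $a<b$ be consecutive elements of $J$ with $a<k\le b$. Since $h\le c$, with equality at $a$ and $b$, we have $\mu_{a+1}\le\gamma_{a+1}$ and $\gamma_b\le\mu_b$. So both $\mu_k$ and $\gamma_k$ lie in the interval $[\mu_{a+1},\mu_b]$. For $a<j<b$ we have $\mu_{j+1}-1\le2(\mu_j-1)$. Hence
$$
\mu_b-1\le2^{b-a-1}(\mu_{a+1}-1)\le2^{\ell-2}(\mu_{a+1}-1),
$$
and both inequalities follow.
\end{pf}

\section{Examples and problems}

We first check that Theorems \ref{gap} and \ref{Fib} are sharp in low rank.

\begin{example}
The Coxeter arrangements of types $H_3$, $F_4$ and $H_4$ have exponents
$$
(1,5,9),\qquad(1,5,7,11),\qquad(1,11,19,29).
$$
No proper parabolic subgroup of rank at least two has exponents forming a subsequence of these. So by Theorem \ref{modular} these arrangements have no proper modular flat. We have $d_3=2d_2-1$ for $H_3$, and $d_4=d_3+d_2-1$ for $F_4$ and $H_4$. In particular, $2d_k$ cannot be replaced by $2d_k-1$ in Theorem \ref{gap}.
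\end{example}

\begin{example}
More than one flat may be needed in Theorem \ref{gap}. For $4\le a\le b$, the arrangement defined by
$$
zw(z-w)\prod_{i=1}^a(x-iz)\prod_{j=1}^b(y-jw)=0
$$
is supersolvable with exponents $(1,2,a,b)$. The gap at $k=2$ comes from $X_1=\{x=z=0\}$ and $X_2=\{y=w=0\}$. No single flat has exponents $(1,a,b)$, since a flat of codimension three lies on at most $b+3$ hyperplanes.
\end{example}

\begin{example}
The assumption on the characteristic is needed. The $21$ lines defined over $\mathbb{F}_4$ in the projective plane over $\overline{\mathbb{F}}_2$ form a supersolvable arrangement with exponents $(1,4,16)$. Delete the seven lines defined over $\mathbb{F}_2$ one at a time. Every $\mathbb{F}_4$-point stays on at least two lines, so each deleted line has five intersection points. By Terao's deletion theorem (Theorem 4.51 in \cite{OT}), the remaining $14$ lines form a free arrangement with exponents $(1,4,9)$, and $9\ge2\cdot4$. A modular point would have multiplicity $5$ or $10$, but all multiplicities are $2$ or $4$.
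\end{example}

Theorem \ref{modular} also computes Solomon-Terao polynomials of non-free arrangements.

\begin{example}
Let $\A_1$ be defined by $xyz(x+y+z)=0$. Let $\A_2$ be an arrangement of type $H_3$ in the variables $z,u,w$ which contains $\{z=0\}$. Put $\A:=\A_1\cup\A_2$ in $\CC^5$ and $X:=\{x=y=z=0\}$. A derivation $\psi\in D(\A_1)$ with $\psi(z)=gz$ lifts to $\psi+g(u\partial_u+w\partial_w)\in D(\A)$. So $X$ is modular by Lemma \ref{surj}, and $\F_X\simeq\A_2$. Using the value of $\Psi(\A_1;x,t)$ computed in \S6 of \cite{A2}, we obtain
$$
\Psi(\A;x,t)=\bigl(1+2x-(x+5x^2)t+4x^3t^2-x^4t^3\bigr)\prod_{e\in\{5,9\}}\Bigl(\frac{1-x^e}{1-x}-tx^e\Bigr).
$$
\end{example}

We do not know whether the exponential bounds in Theorems \ref{Fib} and \ref{coarse} have the right order of growth.

\begin{problem}
Let $\A$ be a free arrangement in characteristic zero without proper modular flats. Is $d_{k+1}\le d_k+d_2-1$ for all $k$?
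\end{problem}

By Theorem \ref{Fib} the answer is yes for $\ell\le4$. Equality holds at $k=\ell-1$ for the Coxeter arrangements of types $E_6$, $E_7$ and $E_8$.

\begin{problem}
Can the factor $2^{\ell-2}$ in Theorem \ref{coarse} be replaced by a polynomial in $\ell$?
\end{problem}

\begin{thebibliography}{MSS}

\bibitem[A1]{A1}
T. Abe, Divisionally free arrangements of hyperplanes.
\textit{Invent. Math.} \textbf{204} (2016), 317--346.

\bibitem[A2]{A2}
T. Abe, Addition-deletion theorems for the Solomon-Terao polynomials and $B$-sequences of hyperplane arrangements.
arXiv:2305.10283 (2023).

\bibitem[AY]{AY}
T. Abe and M. Yoshinaga, Splitting criterion for reflexive sheaves.
\textit{Proc. Amer. Math. Soc.} \textbf{136} (2008), 1887--1891.

\bibitem[AAS]{AAS}
C. Anghel, C. Anghel and R. Stan, Counterexamples to the generalized Terao conjecture for 21 lines.
arXiv:2612.11666 (2026).

\bibitem[FP]{FP}
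M. Falk and N. Proudfoot, Parallel connections and bundles of arrangements.
\textit{Topology Appl.} \textbf{118} (2002), 65--83.

\bibitem[HL]{HL}
D. Huybrechts and M. Lehn, \textit{The geometry of moduli spaces of sheaves}. Second edition, Cambridge University Press, 2010.

\bibitem[K]{K}
J. Koll\'ar, Flatness criteria.
\textit{J. Algebra} \textbf{175} (1995), 715--727.

\bibitem[LLM]{LLM}
T. Le, C. Lowen and J. McCullough, Koszul Orlik-Solomon algebras from non-supersolvable arrangements.
arXiv:2609.03836 (2026).

\bibitem[Lo]{Lo}
L. Lov\'asz, Flats in matroids and geometric graphs. In \textit{Combinatorial surveys}, Academic Press, 1977, 45--86.

\bibitem[M]{M}
H. Matsumura, \textit{Commutative ring theory}. Cambridge University Press, 1986.

\bibitem[MSS]{MSS}
F. Monteiro, H. N. S\'a Earp and T. S. R. Silva, Foliations, free cores, and Terao's conjecture for seventeen lines.
arXiv:2611.14689 (2026).

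\bibitem[N]{N}
H. Narayanan, The principal lattice of partitions of a submodular function.
\textit{Linear Algebra Appl.} \textbf{144} (1991), 179--216.

\bibitem[OT]{OT}
P. Orlik and H. Terao, \textit{Arrangements of hyperplanes}. Springer-Verlag, Berlin, 1992.

\bibitem[Pa]{Pa}
L. Paris, Intersection subgroups of complex hyperplane arrangements.
\textit{Topology Appl.} \textbf{105} (2000), 319--343.

\bibitem[Pe]{Pe}
J. V. Pereira, Vector fields, invariant varieties and linear systems.
\textit{Ann. Inst. Fourier} \textbf{51} (2001), 1385--1405.

\bibitem[ST]{ST}
L. Solomon and H. Terao, A formula for the characteristic polynomial of an arrangement.
\textit{Adv. Math.} \textbf{64} (1987), 305--325.

\bibitem[T]{T}
H. Terao, Generalized exponents of a free arrangement of hyperplanes and Shephard-Todd-Brieskorn formula.
\textit{Invent. Math.} \textbf{63} (1981), 159--179.

\bibitem[To]{To}
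\c{S}. Toh\v{a}neanu, Free arrangements with low exponents.
arXiv:1707.07091 (2017).

\bibitem[Ts]{Ts}
S. Tsujie, A counterexample to Terao's conjecture for free hyperplane arrangements over $\mathbb{F}_{121}$.
arXiv:2611.35004 (2026).

\bibitem[Y]{Y}
M. Yoshinaga, Freeness of hyperplane arrangements and related topics.
arXiv:1212.3523 (2012).

\end{thebibliography}
\end{document}
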